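# The minimax values of the Willmore energy of tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a regular homotopy which applies a Dehn twist to the Clifford torus must reach Willmore energy $4\pi^2/\sqrt3$, in any codimension. In $S^n$, $n\ge5$, this value is optimal, with the equilateral minimal torus as the mountain pass. More generally, if the codimension is left free, then every compact family of immersed tori has minimax energy $2\pi^2$ or $4\pi^2/\sqrt3$, and its monodromy decides which. These results follow from a sharp bound for the conformal type: a torus whose reduced modulus has real part $1/2$ has energy at least $4\pi^2/\sqrt3$, with equality only for the equilateral torus.

## 1 Introduction

For an immersion $f:\Sigma\to S^n$ of a closed surface let
$$\mathcal W(f)=\int_\Sigma\Big(1+\tfrac14|\vec H|^2\Big)\,d\mu .$$
This equals $\frac14\int|\vec H|^2d\mu$ for a stereographic image in $\mathbb R^n$, and it is Möbius invariant. Every torus is conformal to exactly one of
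$$T_{a,b}=\mathbb R^2/2\pi\big(\mathbb Z(1,0)+\mathbb Z(a,b)\big),\qquad 0\le a\le\tfrac12,\quad b>0,\quad a^2+b^2\ge1 .$$
The Clifford torus $2^{-1/2}(e^{i\theta_1},e^{i\theta_2})$ in $S^3$ has $(a,b)=(0,1)$ and energy $2\pi^2$. The equilateral torus $3^{-1/2}(e^{i\theta_1},e^{i\theta_2},e^{i(\theta_1+\theta_2)})$ in $S^5$ has $(a,b)=(\frac12,\frac{\sqrt3}2)$ and energy $4\pi^2/\sqrt3$.

Kuwert and Schätzle [KS] proved that suitable energy bounds confine the conformal type of a surface in $\mathbb R^3$ or $\mathbb R^4$ to a compact set. The least energy of a torus is now known to be $2\pi^2$, by Marques and Neves [MN] for $n=3$ and by Ni and Wang [NW] for all $n$. Here we determine the energy at which the conformal type can leave the cell of the square torus in Teichmüller space.

**Theorem 4.1.** *Let $f:T_{a,b}\to S^n$ be a conformal immersion, where $a=\frac12$ or $b\ge\sqrt3$. Then*
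$$\mathcal W(f)\ge 4\pi^2/\sqrt3 .$$
*For $a=\frac12$, equality holds only for Möbius images of the equilateral torus.*

For the single class $(\frac12,\frac{\sqrt3}2)$ the inequality is due to Li and Yau [LY], and the equality case is Theorem 6.2 of Kusner and Wang [KW]. The conformal area bounds of [LY, MR] fall below $4\pi^2/\sqrt3$ as soon as $b$ increases; see also Bryant [Br]. Minimizers in classes near the square class were identified in [NS, HN]. For $a=0$ and $b=\sqrt3$ our bound is attained by a product torus, as the two-lobe conjecture [HP] predicts.

The main application concerns minimax problems, in the spirit of Kusner's problem on the cost of the sphere eversion, see [Ri].

**Theorem 5.1.** *Let $f_0$ be the Clifford torus, and let $\psi$ be a diffeomorphism of its domain whose matrix on homology is not a signed permutation, for instance a Dehn twist. Every regular homotopy in $S^n$ from $f_0$ to $f_0\circ\psi$ satisfies $\max_t\mathcal W(f_t)\ge4\pi^2/\sqrt3$. For $n\ge5$ there is an isotopy attaining this bound. Any homotopy attaining it passes through a Möbius image of the equilateral torus.*

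Families with more parameters give no further values. By a *family of tori* we mean a smooth torus bundle over a compact connected manifold, together with immersions of the fibres into $S^n$ which vary continuously in $C^\infty$. Its *stable width* is the infimum of $\max\mathcal W$ over all families homotopic to it in some $S^{n'}\supset S^n$.

**Theorem 5.2.** *The stable width of a family of tori is attained. It equals $2\pi^2$ if the monodromy preserves a set $\{\pm\xi_1,\pm\xi_2\}$, where $\xi_1,\xi_2$ is a basis of $H^1(T^2,\mathbb Z)$. Otherwise it equals $4\pi^2/\sqrt3$.*

We do not determine the minimax values in $S^3$ or $S^4$.

In Section 2 we bound $\mathcal W$ from below using a Möbius gauge that moves along the torus. Section 3 treats $a=\frac12$, $b\le\sqrt3$, with a gauge moving on a circle. In Section 4 a different gauge reduces the case $b\ge\sqrt3$ to an inequality for curves. Section 5 contains the minimax theorems, and the inequality for curves is proved in Section 6. Averaging over parallel closed geodesics, and using the second Fourier coefficient of $|f|^2=1$, are ideas from [NW]. Our gauges extend the balancing of Hersch and Li–Yau and the conformal barycentre of Douady and Earle [DE]. The connection with hyperbolic elastic curves is classical, see Langer and Singer [LS].

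## 2 Preliminaries

Let $\mathbb H=\{\langle p,p\rangle=-1\}\subset\mathbb R^{n+1,1}$ be the upper hyperboloid, and let $o=(0,1)$. For a conformal immersion $f:T_{a,b}\to S^n$ put $F_0=(f,1)$. We use coordinates $(x,y)$, and a bar denotes the mean over $x\in[0,2\pi]$.

A *gauge* is a $C^1$ curve $p(y)$ in $\mathbb H$ of period $2\pi b$. We put $V=p'$ and denote covariant differentiation along a curve by $D$. The lift $F=-F_0/\langle F_0,p\rangle$ has the form $F=p+\varphi$, where $\varphi(x,y)$ is a unit vector in $T_{p(y)}\mathbb H$. Let $c=\bar\varphi$. Since $F_y=V+D\varphi+\langle V,\varphi\rangle p$, conformality gives
$$\omega:=\langle F_x,F_x\rangle=|\varphi_x|^2=|V+D\varphi|^2-\langle V,\varphi\rangle^2. \tag{2.1}$$

**Lemma 2.1.** *For every gauge,*
$$\mathcal W(f)\ge2\pi\int_0^{2\pi b}J\,dy,\qquad J=\bar\omega+\overline{\langle V,\varphi\rangle^2}-\langle V,V+Dc\rangle .$$

**Proof:** By approximation we may assume that $p$ is smooth. For the lift $F_0$ the Willmore integrand is $\langle\Delta F,\Delta F\rangle/4\omega$, with the flat Laplacian. Multiplying the lift by $e^s$ changes this expression by $-\Delta s$. Hence $\mathcal W=\int\omega\langle N,N\rangle\,dx\,dy$, where $N=\Delta F/2\omega$.

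We have $\langle N,F\rangle=-1$ and $N\perp F_x,F_y$. Let $p^\perp$ be the component of $p$ orthogonal to $F_x,F_y$. Then $N-p^\perp$ is orthogonal to the null vector $F$, so
$$0\le\omega\langle N-p^\perp,N-p^\perp\rangle=\omega\langle N,N\rangle-\langle\Delta F,p\rangle-\omega-\langle V,\varphi\rangle^2 .$$
Now integrate by parts. ∎

## 3 Estimate for short tori

**Theorem 3.1.** *If $a=\frac12$ and $\frac{\sqrt3}2<b\le\sqrt3$, then $\mathcal W(f)>4\pi^2/\sqrt3$.*

We put
$$\vartheta=y/b,\qquad \beta=b/\sqrt3,\qquad d=\beta-\tfrac12\in(0,\tfrac12],\qquad K=b^{-2}=1/(3\beta^2).$$
The gauge will be a circle $p=\exp_o(\rho e^{i\vartheta})$, where $\mathbb C$ is identified with a plane $\Pi\subset T_o\mathbb H$. We abbreviate
$$S=\sinh\rho,\qquad C=\cosh\rho=1+\eta,\qquad \sigma=SC/\sqrt3 .$$
Let $S_0>0$ be the largest $S\le\frac12$ with $\sigma\le d$. For $S\le S_0$ we have $\eta<0.12$. Radial parallel transport identifies $T_p\mathbb H$ with $T_o\mathbb H$. Then $bV=iSe^{i\vartheta}$, while $bD=\partial_\vartheta+i\eta$ on $\Pi$ and $bD=\partial_\vartheta$ on $\Pi^\perp$.

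**Lemma 3.2.** *After a Möbius transformation and a translation in $y$, there is such a gauge with $S\le S_0$, for which $c$ has mean zero and first harmonic $c_+e^{i\vartheta}+c_-e^{-i\vartheta}\in\Pi$, where $c_+\ge c_-\ge0$. With $m_\pm=c_\pm^2$, one of the following holds:*

1. $m_+=\frac13$;
2. $m_+<\frac13$ *and* $S=0$;
3. $m_+>\frac13$ *and* $S=S_0$;
4. $m_+=m_->\frac13$.

**Proof:** For $|q|<1$ let $M_q$ be the usual Möbius transformations, which converge off one point to the constant $q$ as $q$ approaches the sphere. Let $X(\vartheta)$ be a first harmonic with $|X|\le\rho_0=\operatorname{arsinh}S_0$. Form $c$ for $M_q\circ f$ and the gauge $\exp_oX$. The Fourier coefficients of $c$ extend continuously to $|q|=1$. There $\langle\varphi,q\rangle>0$, because $S_0<1$.

The first harmonic of $c$ is an ellipse with semiaxes $c_+\pm c_-$. When $c_+>c_-$, normalizing both semiaxes gives a parametrized unit circle which depends continuously on the ellipse. Let $\Theta_\varepsilon$ be this circle multiplied by
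$$\rho_0\,\chi\big((m_+-\tfrac13)/\varepsilon\big)\,\chi\big((m_+-m_-)/\varepsilon\big),\qquad\chi(t)=\min(1,\max(0,t)),$$
and let $\Theta_\varepsilon=0$ if $c_+=c_-$. Let $q^*$ be the point of the closed unit ball nearest to $q-\operatorname{mean}c$. By Brouwer's theorem, $(q,X)\mapsto(q^*,\Theta_\varepsilon)$ has a fixed point. The boundary condition shows that $\operatorname{mean}c=0$ there. A subsequential limit as $\varepsilon\to0$ still has $\operatorname{mean}c=0$, hence $|q|<1$, and it has the required properties. ∎

**Proof of Theorem 3.1:** Assume $\mathcal W(f)\le4\pi^2/\sqrt3$ and use the gauge of Lemma 3.2. All $L^2$ norms refer to the flat probability measure. Write $\varphi=c+g_o+g_e$, where $g_o$ is odd and $g_e$ is even under $x\mapsto x+\pi$. Since $a=\frac12$, the function $g_o$ has half-integer frequencies in $\vartheta$. Let $E$ be the mean of $\omega$, and put
$$\tau=\|\langle V,\varphi\rangle\|^2,\qquad R=1-\|c\|^2,\qquad z=S+Cc_+,\qquad\kappa=(1+4R)/6 .$$
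Lemma 2.1 and Wirtinger's inequality in $x$ give
$$E+\tau\le K(\beta+Sz),\qquad E\ge R+3\|g_e\|^2. \tag{3.1}$$

*Step 1: a Fourier estimate.* For integer $j\ge1$ let $s_j$ be the norm of the part of $c$ with frequencies $\pm j$. For half-integer $j>0$ define $s_j$ likewise using $g_o$. Let $\sum\zeta_j(x)e^{ij\vartheta}$ be the $\Pi$-component of $g_o$. By (2.1) and $(1-\eta)^2\ge1-S^2$,
$$\frac{E+\tau}K\ge z^2+(1-S^2)m_-+\tfrac14s_{1/2}^2-\delta+\sum_{j\ge3/2}(j-\eta)^2s_j^2, \tag{3.2}$$
where $\delta=(\eta-\eta^2)\|\zeta_{-1/2}\|^2$.

The part of $\langle V,g_o\rangle$ with frequency $3/2$ shows that $\tau/K\ge\frac12S^2\|\zeta_{5/2}-\zeta_{-1/2}^*\|^2$, where $*$ is complex conjugation. For $S>0$ one has $(\eta-\eta^2)(2/S^2+3/2)\le1$. Cauchy–Schwarz therefore gives the first of the bounds
$$\delta\le\tau/K+\tfrac23s_{5/2}^2,\qquad\delta\le S^2/3. \tag{3.3}$$
The second holds because $\eta\le S^2/2$, and $R\le\frac23$ whenever $S>0$.

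Integrating $|\varphi|^2=1$ against $\cos2\vartheta$ yields
$$c_+c_-\le s_{1/2}s_{3/2}+\sum_{j\ge1/2}s_js_{j+2}+\|g_e\|^2 .$$
Let $0\le t\le\frac34$. Note that $\frac1{1.65}+\frac1{4.5}<\frac56$ and $\kappa=\frac56R+\frac16\|c\|^2$. Thus Young's inequality gives
$$2tc_+c_--t^2\kappa\le1.65\,s_{3/2}^2+4.5\,s_{5/2}^2+6\sum_{j\ge3}s_j^2+\tfrac32\|g_e\|^2. \tag{3.4}$$
For $j\ge\frac32$, the weight $(j-\eta)^2$ exceeds the sum of the coefficients of $s_j^2$ in (3.3) and (3.4). The excess is more than $\frac14$ for half-integer $j$, and more than $\frac74$ for integer $j$.

Now let $\nu\in[1,\frac74]$ satisfy $\lambda:=K(\nu-\frac14)\le1$, and put $P=\nu-1+S^2$. Combine the two bounds (3.3) with weights $\lambda$ and $1-\lambda$, and insert the result and (3.4) into (3.2). Add $\nu-\frac14$ times the second inequality of (3.1), and use the first. We obtain
$$\mathcal F+\mathcal G\le0, \tag{3.5}$$
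where
$$\mathcal F=z^2+\nu(1-m_+)-(1+\lambda)(\beta+Sz)-(1-\lambda)\tfrac{S^2}3,\qquad \mathcal G=2tc_+c_--t^2\kappa-Pm_- .$$
Equality in (3.5) requires equality in (3.1), $g_e=0$, and $s_j=0$ for all integers $j\ge2$. Regarding $\mathcal F$ as a function of $c_+$, we compute
$$\mathcal F\big(\tfrac1{\sqrt3}\big)=(1-\lambda)(\sigma-d)+2\lambda\big(d^2-\tfrac{S^2}3\big),\qquad \mathcal F'=(1-\lambda)SC+2(C^2-\nu)c_+ . \tag{3.6}$$

*Step 2: choice of $\nu$.* Unless stated otherwise we take
$$\nu=\tfrac14+\tfrac32\beta(1-S^2),\qquad\text{so that}\qquad\lambda=(1-S^2)/(2\beta).$$
As $\beta>\frac12$, $\beta\ge\frac12+S/\sqrt3$ and $S\le\frac12$, we have $1<\nu\le\frac74$ and $0<P\le\beta(\frac34-\frac12S^2)$.

We claim that $\mathcal F(1/\sqrt3)\ge0$, strictly if $S>0$. Indeed
$$2\beta\,\mathcal F(1/\sqrt3)=(2d+S^2)(\sigma-d)+2(1-S^2)(d^2-S^2/3)$$
is concave in $d\in[\sigma,\frac12]$. At $d=\sigma$ it equals $\frac23(1-S^2)S^4$. At $d=\frac12$ it equals $S$ times
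$$\tfrac1{\sqrt3}C^3-\tfrac53S+\tfrac23S^3\ \ge\ \tfrac{\sqrt3}2S^2-\tfrac76S+\tfrac1{\sqrt3}-\tfrac16\ >\ 0 .$$
Here we used $C^3\ge1+\frac32S^2$ and $\frac23S^3\ge\frac12S-\frac16$, and the last quadratic has negative discriminant.

Next, (3.1) gives $\kappa\le\hat\kappa(c_+):=\frac16\big(1+4K(\beta+Sz)\big)$. For $c_+=1/\sqrt3$ we have $Sz=\sigma+S^2\le0.65S+S^2$ and $\frac43Sz\le\frac12+\sigma\le\beta\le1$. Hence
$$3\beta\hat\kappa=\frac\beta2+\frac23+\frac{2Sz}{3\beta}\le\frac76+\frac23Sz,$$
and consequently
$$3P\hat\kappa(1/\sqrt3)\le\tfrac78+0.325\,S-\tfrac1{12}S^2-\tfrac{0.65}3S^3-\tfrac13S^4<1. \tag{3.7}$$
For the last step, the polynomial is concave on $[0,\frac12]$, and at $S=0.45$ it has value below $0.98$ and slope of modulus below $0.01$. Since $\hat\kappa(c_+)/c_+^2$ is decreasing, we get $P\kappa<m_+$ whenever $m_+\ge\frac13$. In that situation the choice $t=Pc_-/c_+$ gives
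$$\mathcal G=Pm_-(1-P\kappa/m_+)\ge0. \tag{3.8}$$

*Step 3: the four cases of Lemma 3.2.*

In case 1, (3.5) and (3.8) force $S=m_-=0$ and equality in (3.5). Then $\frac23=R=E=K\beta=1/(3\beta)$, contradicting $\beta>\frac12$.

In case 2 we have $\mathcal F=P(\frac13-m_+)$, and $3P\kappa<1$ by (3.7). With $t=3Pc_+c_-$ we get $\mathcal F+\mathcal G\ge P(\frac13-m_+)(1-3m_-)>0$.

In case 3, suppose first that $S=\frac12$. Then $\beta>0.82$, $\lambda<0.46$ and $\nu\le\frac{11}8$. By (3.6), $\mathcal F'\ge0.3-0.25>0$ on $[0,1]$. Thus $\mathcal F>0$, and (3.8) applies. If instead $\sigma=d$, we take $\nu=1$. Then $\mathcal F(1/\sqrt3)>0$ and $\mathcal F'\ge0$ by (3.6). Moreover (3.8) remains valid, since now $P=S^2\le\frac14$ and $\kappa<1$.

In case 4 we have $\mathcal F'\ge-2Pc_+$, so $\mathcal F\ge-P(m_+-\frac13)$. Also $R\le\frac13$, so $P\kappa\le\frac7{24}$. With $t=P$ we find $\mathcal G=P(m_+-P\kappa)>P(m_+-\frac13)$.

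Each of the last three cases contradicts (3.5). ∎

## 4 Reduction to curves

We call a unit speed $W^{2,2}$ curve $\Gamma=(\gamma,\varsigma)$ in $\mathbb H\times\mathbb R$ *periodic of length $\ell$* if $\gamma$ and $w=\varsigma'$ have period $\ell$. With the curvature vector $A=D\Gamma'$ we put
$$\mathcal E(\Gamma)=\int_0^\ell\big(\tfrac14|A|^2+w^2\big)\,ds .$$

**Proposition 4.2.** *For any conformal immersion of $T_{a,b}$, the energy $\mathcal W(f)$ is at least $2\pi$ times the infimum of $\mathcal E$ over periodic curves of length at least $2\pi b$.*

**Proof:** Fix $\theta,\varepsilon\in(0,1)$.

*Step 1: a convex potential.* Let $B(y,p)=\overline{\log(-\langle F_0,p\rangle)}$. This is a proper function of $p$, because the image of $dx$ under $f(\cdot,y)$ has no atoms. For $\gamma\in\mathbb H$ define
$$\Phi(y,\gamma)=\max_{p\in\mathbb H}\big[\theta B(y,p)-\log(-\langle p,\gamma\rangle)\big]\ \ge\ \theta B(y,\gamma).$$
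Write $rp=P=\gamma+Y$, with $Y\perp\gamma$ and $r^2=1-|Y|^2$. The bracket becomes
$$\theta\,\overline{\log(-\langle F_0,\gamma+Y\rangle)}+\tfrac{1-\theta}2\log(1-|Y|^2).$$
It has negative definite Hessian in $Y$ and tends to $-\infty$ as $|Y|\to1$. So there is a unique maximizer $Y(y,\gamma)$. It is smooth, and $\nabla\Phi=Y$. With $\varphi$ and $c$ formed at the maximizing $p$, stationarity reads
$$r\gamma=p+\theta c,\qquad\text{whence}\qquad r^2=1-\theta^2|c|^2. \tag{4.1}$$

We show that $\nabla^2\Phi>0$. For a unit vector $e\perp\gamma$, let $\Omega$ be the infinitesimal boost with $\Omega\gamma=e$ and $\Omega e=\gamma$. Then
$$\Phi(y,e^{t\Omega}\gamma)-\Phi(y,\gamma)\ge\theta\,\overline{\log(-\langle F,e^{t\Omega}p\rangle)},$$
with equality at $t=0$. Put $\xi=\Omega p$, so that $r\xi=e+\langle Y,e\rangle\gamma$. From (4.1) we get $r^2|\xi|^2+\theta^2\langle c,\xi\rangle^2=1$. The second derivative of the right hand side at $t=0$ is therefore
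$$1-(1-\theta)|\xi|^2-\theta\,\overline{\langle\varphi,\xi\rangle^2}=\theta\,\overline{|\varphi\wedge\xi|^2}-\theta^2|c\wedge\xi|^2>0 .$$

*Step 2: choice of the curve.* We look for a solution of period $2\pi b$ of
$$\gamma'=u\mathbf p,\qquad D\mathbf p=2\mu\,Y(y,\gamma), \tag{4.2}$$
$$u=\max\big(\varepsilon,(1+|\mathbf p|^2)^{-1/2}\big),\qquad\mu=u(1+|\mathbf p|^2). \tag{4.3}$$
Take continuous periodic functions $\varepsilon\le u\le1$ and $1\le\mu\le M$. The functional $\int\big(|\gamma'|^2/(4u)+\mu\Phi\big)\,dy$ is coercive and strictly geodesically convex. Its unique periodic minimizer solves (4.2).

At a maximum of $\cosh\operatorname{dist}(o,\gamma)$, equation (4.2) shows that the outward radial derivative of $\Phi$ is nonpositive. By convexity, $\Phi(y,\gamma)\le\Phi(y,o)$ there. Thus $\gamma$ lies in a compact set independent of $u$, $\mu$ and $M$. At a maximum of $|\mathbf p|$ we have
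$$0\ge\langle Y,\mathbf p\rangle'=u\nabla^2\Phi(\mathbf p,\mathbf p)+\langle\partial_yY,\mathbf p\rangle+2\mu|Y|^2 .$$
This bounds $|\mathbf p|$ independently of $u$, $\mu$ and $M$. For large $M$, formula (4.3) therefore defines a continuous compact map of our set of pairs $(u,\mu)$ into itself. Schauder's theorem gives a solution $\gamma\in C^{1,1}$ of (4.2) and (4.3).

*Step 3: the estimate.* We use the gauge $p=(\gamma+Y)/r$, and put $\tilde c=\theta c$ and $v=|\gamma'|$. The field $\zeta=D\tilde c+(r'/r)(\varphi-\tilde c)$ satisfies
$$\theta\,\overline{|\zeta|^2}\le|D\tilde c|^2+r'^2=\theta\,\overline{\langle D\varphi,\zeta\rangle}.$$
Hence $\theta\,\overline{|D\varphi|^2}\ge|D\tilde c|^2+r'^2$. Wirtinger's inequality gives $\theta\,\overline{|\varphi_x|^2}\ge r^2-2(1-\theta)$. By (4.1),
$$I:=\langle V,\tilde c\rangle^2-\langle V,V+D\tilde c\rangle=\langle P',\gamma\rangle^2-\langle P',\gamma'\rangle,$$
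$$r^2v^2+I=|D\tilde c|^2+r'^2+\langle V,D\tilde c\rangle .$$
The two expressions for $\omega$ in (2.1) now yield
$$\theta J\ge r^2\max(1,v^2)+I-2(1-\theta). \tag{4.4}$$

Let $\Gamma=(\gamma,\varsigma)$ with $\varsigma'=u$. Its speed is $N=\max\big(1,\varepsilon\sqrt{1+|\mathbf p|^2}\big)$, so its length is at least $2\pi b$. Also $\max(1,v^2)\ge N^2-\varepsilon^2$. Let $T$ be the unit tangent of $\Gamma$, and let $\hat Y=(Y,0)$. Since $\Gamma'=u(\mathbf p,1)$, equations (4.2) and (4.3) show that the curvature vector is $A=2\hat Y^\perp$. Integrating $\langle DY,\gamma'\rangle$ by parts, we get
$$\int(r^2N^2+I)\,dy=\int\big(u^2-N^2|\hat Y^\perp|^2+\langle\hat Y,D\Gamma'\rangle\big)dy=\int\big(u^2+\tfrac14N^2|A|^2+N'\langle\hat Y,T\rangle\big)dy .$$
The last term is nonnegative, because $\langle\hat Y,T\rangle$ is a positive multiple of $(|\mathbf p|^2)'$. As $N\ge1$, the remaining terms integrate to at least $\mathcal E(\Gamma)$. Combine this with (4.4) and Lemma 2.1, and let $\theta\to1$ and $\varepsilon\to0$. ∎

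**Proof of Theorem 4.1:** Proposition 4.2 and Theorem 6.1 below give $\mathcal W(f)\ge4\pi^2/\sqrt3$ for $b\ge\sqrt3$, with strict inequality for $b>\sqrt3$. Theorem 3.1 gives strict inequality for $a=\frac12$ and $\frac{\sqrt3}2<b\le\sqrt3$. In the remaining class $(\frac12,\frac{\sqrt3}2)$ the assertion is [LY] and [KW, Theorem 6.2]. ∎

## 5 The minimax values

If $a<\frac12$, the vectors $\pm2\pi(1,0)$ and $\pm2\pi(a,b)$ are strictly shorter than all other primitive lattice vectors. They single out a basis of homology, and dually one of cohomology, up to order and signs. This basis is locally constant in a family of tori with $a<\frac12$.

For upper bounds we use the homogeneous embeddings
$$h_t=(2+t)^{-1/2}\big(e^{i\theta_1},\,e^{i\theta_2},\,\sqrt t\,e^{i(\theta_1+\theta_2)}\big),\qquad0\le t\le1,$$
compare [Br]. They join the Clifford torus to the equilateral torus in $S^5$. Their metrics are flat, and direct computation gives
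$$\mathcal W(h_t)=2\pi^2\frac{1+4t+t^2}{(1+2t)^{3/2}},\qquad\frac d{dt}\mathcal W(h_t)=2\pi^2\frac{(1-t)^2}{(1+2t)^{5/2}}\ge0 .$$

We recall Conway's tree [Co]. Its edges are the bases $\{\pm\xi_1,\pm\xi_2\}$ of $H^1(T^2,\mathbb Z)$. Its vertices are the triples $\{\pm\xi_1,\pm\xi_2,\pm(\xi_1+\xi_2)\}$, and incidence is inclusion. On a flat torus, let $e^{i\theta_1},e^{i\theta_2}$ be the characters representing $\xi_1,\xi_2$. We assign the path $h_t$ to the segment from the midpoint of an edge to its vertex. In this way each point of the tree determines an embedding, up to isometries of the target, of energy at most $4\pi^2/\sqrt3$. Its components are the characters, with coefficients varying continuously along the tree.

**Proof of Theorem 5.1:** The distinguished bases of $f_0$ and $f_0\circ\psi$ differ. Hence $a=\frac12$ at some time. Theorem 4.1 gives the lower bound and the last assertion.

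For the isotopy, follow the path in the tree between the two bases. At most three characters are used at any time. At a midpoint the third coefficient vanishes, so the third character may be exchanged there, and we stay in $\mathbb C^3$. We arrive at an $O(6)$-image of $f_0\circ\psi_0$, where $\psi_0$ is the linear map isotopic to $\psi$. Since the Clifford torus lies in $S^3$, the isometry can be chosen in $SO(6)$. A path of rotations and an isotopy from $\psi_0$ to $\psi$ complete the construction. ∎

**Proof of Theorem 5.2:** The width is at least $2\pi^2$, since every immersed torus has at least this energy by [NW, Theorem 1.1]. If the width is less than $4\pi^2/\sqrt3$, then Theorem 4.1 gives a homotopic family with $a<\frac12$ on all fibres. The monodromy then preserves the distinguished basis.

Conversely, let $f$ be any family, and give each fibre its flat conformal metric. The trees of the fibres form a bundle with contractible fibres, which has a section. If the monodromy preserves a basis up to order and signs, we take the corresponding midpoint as the section.

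Over the sets of a finite open cover of the base, the section gives families $h^j$ of homogeneous embeddings. Choose functions $\rho_j$ subordinate to the cover with $\sum\rho_j^2=1$. On each fibre, $h=(\rho_jh^j)_j$ is congruent to any of the $h^j$ defined there. Thus $\mathcal W(h)\le4\pi^2/\sqrt3$, and $\mathcal W(h)=2\pi^2$ for the midpoint section. Finally, $(f\cos t,\,h\sin t)$ for $0\le t\le\frac\pi2$ is a homotopy through immersions from $f$ to $h$. ∎

## 6 An inequality for elastic curves

Put $L=2\sqrt3\,\pi$, so that $2\pi/\sqrt3=L/3=4\pi^2/L$.

**Theorem 6.1.** *Every periodic curve in $\mathbb H\times\mathbb R$ of length at least $L$ has $\mathcal E\ge2\pi/\sqrt3$. For $L'>L$, the infimum over lengths at least $L'$ is strictly larger.*

**Proof:** We minimize $\mathcal E$ among periodic curves with length in a compact interval $[\ell_1,\ell_2]$, where $L\le\ell_1<\ell_2$. A minimizer exists by the direct method. Replacing $w$ by $|w|$, we may assume $w\ge0$.

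Let $\ell$ be the length of the minimizer and $\Lambda$ the multiplier of the length, so that the curve is critical for $\mathcal E-\Lambda\ell$. If $\ell>\ell_1$, then $\Lambda\le0$. We shall prove:

**(A)** if $\Lambda\le0$, then $\mathcal E\ge\min\{7\pi/6,\ \ell/4+\pi^2/\ell\}$;

**(B)** if $\ell=L$, then $\mathcal E\ge2\pi/\sqrt3$.

Taking $\ell_1=L$, these give the first assertion, and they show that equality forces $\ell=L$. For $\ell_1=L'$, a minimizer either satisfies (A) or minimizes at the fixed length $L'$. This gives the second assertion.

Write $v=|\gamma'|=\sqrt{1-w^2}$. If $\gamma$ is a point, or a circle traversed with constant speed, then
$$\mathcal E/\ell\ge\tfrac14\big(v^4+4\pi^2v^2/\ell^2\big)+1-v^2\ge\tfrac14+\pi^2/\ell^2 .$$
Both claims follow, so we exclude this case. Then $\Gamma$ is not a geodesic, and it is a smooth solution of its Euler equation, as usual for elastic curves. Since $\varsigma$ need not close up, $w$ satisfies a homogeneous linear equation of second order. Hence either $w\equiv0$ or $w>0$ everywhere.

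By Reshetnyak's majorization theorem [Re], there is a closed convex curve $\tilde\gamma$ in the hyperbolic plane, possibly a doubled segment, which has the same speed as $\gamma$ and whose chords are no shorter. Comparing short chords with arcs shows that its curvature is at most that of $\gamma$ wherever $v>0$. So $(\tilde\gamma,\varsigma)$ is also a minimizer. We may thus assume that $\gamma$ is planar and convex.

*Case 1: $w\equiv0$.* The curvature $k\ge0$ is nonconstant and solves $2k''+k^3+(4\Lambda-2)k=0$. In particular it is positive. Integration gives
$$k^2/4=\alpha+\alpha_1\cos\phi,\qquad\phi'=k,\qquad 0<\alpha_1<\alpha=\tfrac12-\Lambda .$$
By the four vertex theorem, $\phi$ increases by at least $4\pi$. Cauchy–Schwarz gives $\mathcal E\ge4\pi^2/\ell$, which proves (B). Moreover,
$$\mathcal E\ge\int_0^{2\pi}\sqrt{\alpha+\alpha_1\cos\phi}\,d\phi\ge4\sqrt{2\alpha},$$
which proves (A).

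*Case 2: $w>0$.* Define $Y\perp\gamma$ and $q=\langle Y,\gamma'\rangle$ by $D\gamma'=2Y-2q\gamma'$. Put $P=\gamma+Y$ and $\varrho=-\langle P,P\rangle=1-|Y|^2$. The integrand of $\mathcal E$ equals
$$-\langle P,P\rangle+\langle P,\gamma''\rangle+\langle P,\gamma'\rangle^2=1+w^2-\varrho-q^2,$$
and $P$ maximizes the left side subject to $\langle P,\gamma\rangle=-1$. We may therefore vary $\gamma$ and $P$ independently under the constraints $\langle\gamma,\gamma\rangle=\langle P,\gamma\rangle=-1$. With $Q=P'-2qP$, this gives
$$\gamma''+2q\gamma'=2P-(1+w^2)\gamma,\qquad Q'=2\varrho\gamma-(1+w^2)P,\qquad\langle Q,\gamma'\rangle=\Lambda-\varrho-q^2 .$$
The multipliers of the constraints were found by pairing with $\gamma$, and the last equation comes from reparametrization. We deduce
$$w'=-2qw,\qquad q'=1+\Lambda+w^2-q^2-3\varrho,\qquad q^2\le v^2(1-\varrho), \tag{6.1}$$
$$\mathcal E=\tfrac23\int\big(1+w^2-q^2-\tfrac12\Lambda\big)\,ds. \tag{6.2}$$
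For $X=\langle Q,P\rangle$ and $Z=\langle Q,Q\rangle$ we find
$$\varrho'=4q\varrho-2X,\qquad X'=Z-v^2\varrho+2qX,\qquad Z'=4q\varrho-2(1+w^2)X .$$
Thus $Z-(1+w^2)\varrho$ is constant, and so is $(d^2/d\varsigma^2+4)(w^2\varrho)$. Consequently, either $U=\int w\,ds$ is a multiple of $\pi$, or $w^2\varrho$ is constant.

*Case 2a: $U$ is a multiple of $\pi$.* Suppose $\ell=L$. If $U\ge2\pi$, then $\mathcal E\ge U^2/L\ge2\pi/\sqrt3$. If $U=\pi$, then
$$F=\big(\gamma(y),\,e^{ix}\cos\varsigma(y),\,e^{ix}\sin\varsigma(y)\big)$$
is a light cone lift, with $\omega=1$, of a conformal immersion of $T_{1/2,\sqrt3}$. Its energy is $\frac14\int\langle\Delta F,\Delta F\rangle=2\pi\mathcal E$. So Theorem 3.1 proves (B).

For (A), let $t(w)=4(1-w)/(4+3w)\in[0,1]$, and add $\frac13\int(t(w)q)'\,ds=0$ to (6.2). Using (6.1) and $\Lambda\le0$, we obtain
$$3\mathcal E\ge\int\Big[2+2w^2-(2-w^2)t\Big]ds+\int q^2\Big[\frac{(2+w^2)t}{1-w^2}-2-2w\frac{dt}{dw}\Big]ds .$$
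The two brackets equal, respectively,
$$\frac72w+\frac{w^2(3+4w)}{2(4+3w)}\qquad\text{and}\qquad\frac{6w^2(1-w)}{(1+w)(4+3w)^2}.$$
Hence $\mathcal E\ge\frac76U\ge\frac76\pi$.

*Case 2b: $w^2\varrho$ is constant.* Then $X=0$ and $Z=v^2\varrho$. The system (6.1) for $(w,q)$ is autonomous, and it has the first integral
$$h=(q^2+\varrho+w^2-1-\Lambda)/w .$$
Let $g=\det(\gamma',Y)=kv^3/2$, where $k\ge0$ is the curvature of $\gamma$. Then
$$g^2=v^2(1-\varrho)-q^2=w^2\varrho-\Lambda-hw. \tag{6.3}$$
If $w$ were constant, $\gamma$ would be a circle or a point. So $(w,q)$ runs some number $j\ge1$ of times through a closed orbit. On this orbit $w$ has one nondegenerate minimum and one maximum, and $q$ oscillates between values $\pm q_0$. We claim
$$\varrho\ge0,\qquad j\ge2,\qquad\Lambda\le w^2. \tag{6.4}$$

At an extremum of $w$ we have $q=0$. There $Q$ and $\gamma'$ are tangent to the hyperbolic plane and orthogonal to $Y$. In particular $v^2\varrho=Z\ge0$ at the minimum, which proves $\varrho\ge0$. If $g\ne0$ at an extremum, then $Q$ is parallel to $\gamma'$, and so
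$$|\varrho-\Lambda|=\sqrt\varrho\,v^2<v^2. \tag{6.5}$$

Suppose $g=0$ at the minimum of $w$. Since $g$ is smooth and does not change sign, (6.3) forces $h=0$. Thus $g\equiv0$ and $\Lambda=w^2\varrho\le w^2$. The curve $\gamma$ is then a doubled segment, with $w=1$ at both ends, so $j\ge2$.

Otherwise (6.5) holds at the minimum, where also $\varrho-\Lambda=v^2+hw$. Hence $h<0$. By (6.3), $g>0$ everywhere and $k$ is a strictly increasing function of $w$. The four vertex theorem gives $j\ge2$. Now (6.5) holds at both extrema, and both $\varrho$ and $v$ decrease as $w$ increases. This rules out $\varrho<\Lambda$ at the minimum. There we thus have $\varrho-\Lambda=\sqrt\varrho\,v^2\ge\varrho v^2$, that is, $\Lambda\le w^2\varrho$. As $w^2\varrho$ is constant and $\varrho\le1$, this proves (6.4).

Let
$$G=1+w^2-q^2+\max(\Lambda,-\Lambda/2).$$
From (6.1), (6.2) and $0\le\varrho\le1-q^2$ we obtain
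$$G\ge1-q^2,\qquad-2G\le q'\le G,\qquad\mathcal E=\tfrac23\int G\,ds-\max(\Lambda,0)\,\ell .$$
We claim that
$$\tfrac23\int G\,ds\ge2jq_0\qquad\text{and}\qquad\tfrac23\int G\,ds\ge4\tanh(L/6)>3.79. \tag{6.6}$$
The first bound follows by integrating over the rising and falling arcs of $q$. It implies the second if $q_0\ge\tanh(L/6)$. For smaller $q_0$ we use
$$G\ge1-q_0^2+\Big(1-\frac{1-q_0^2}{1-q^2}\Big)G$$
and integrate the last term in the same way. By concavity of $\tanh$,
$$\int G\,ds\ge6q_0+(1-q_0^2)(L-6\operatorname{artanh}q_0)\ge6\tanh(L/6).$$
This proves (6.6), and hence (A).

It remains to prove (B) for $\Lambda>0$. Assume that $\ell=L$ and $\mathcal E<L/3$. By (6.4), $\Lambda L\le\int w^2ds<L/3$. By (6.2) and (6.4), $\int q^2ds>L/2$. Therefore $q_0>1/\sqrt2$ and $\int|q|\,ds>L/2$. As $w'=-2qw$, it follows that $\Lambda\le\min w^2\le e^{-L/j}$. Now (6.6) gives
$$\mathcal E\ge\begin{cases}3.79-Le^{-L/2}>3.7&\text{for }j=2,\\ \sqrt2\,j-Le^{-L/j}>3.9&\text{for }j=3,4,5,\\ 6\sqrt2-L/3>4.8&\text{for }j\ge6.\end{cases}$$
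Since $L/3<3.63$, this is a contradiction. ∎

## References

[Br] Bryant, R., On the conformal volume of 2-tori, arXiv:1507.01485.

[Co] Conway, J. H., The Sensual (Quadratic) Form, Carus Math. Monographs 26, 1997.

[DE] Douady, A., Earle, C., Conformally natural extension of homeomorphisms of the circle, Acta Math. 157 (1986).

[HN] Heller, L., Ndiaye, C. B., First explicit constrained Willmore minimizers of non-rectangular conformal class, arXiv:1710.00533.

[HP] Heller, L., Pedit, F., Towards a constrained Willmore conjecture, arXiv:1705.03217.

[KS] Kuwert, E., Schätzle, R., Closed surfaces with bounds on their Willmore energy, Ann. Sc. Norm. Super. Pisa 11 (2012).

[KW] Kusner, R., Wang, P., Willmore stability of minimal surfaces in the $n$-sphere, arXiv:2611.26238.

[LS] Langer, J., Singer, D., The total squared curvature of closed curves, J. Differential Geom. 20 (1984).

[LY] Li, P., Yau, S. T., A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces, Invent. Math. 69 (1982).

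[MN] Marques, F. C., Neves, A., Min-max theory and the Willmore conjecture, Ann. of Math. 179 (2014).

[MR] Montiel, S., Ros, A., Minimal immersions of surfaces by the first eigenfunctions and conformal area, Invent. Math. 83 (1986).

[NS] Ndiaye, C. B., Schätzle, R., Explicit conformally constrained Willmore minimizers in arbitrary codimension, Calc. Var. 51 (2014).

[NW] Ni, R., Wang, P., The Willmore conjecture for 2-tori in the $n$-sphere, arXiv:2612.14351.

[Re] Reshetnyak, Yu. G., Inextensible mappings in a space of curvature no greater than $K$, Siberian Math. J. 9 (1968).

[Ri] Rivière, T., Willmore minmax surfaces and the cost of the sphere eversion, J. Eur. Math. Soc. 23 (2021).
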